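\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ga}{\Gamma}
\newcommand{\KB}{\overline{K}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ess}{ess}
\DeclareMathOperator{\End}{End}

\begin{document}

\title[The Effective Bogomolov Conjecture in abelian varieties]
{The Effective Bogomolov Conjecture for curves in arbitrary abelian varieties over function fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cinkir proved the Effective Bogomolov Conjecture for a semistable curve in its Jacobian over a function field of characteristic $0$. We replace the Jacobian by any polarized quotient of dimension at least $2$, in any characteristic. Unless the image of the curve is constant up to translation, each of its translates has only finitely many points of height at most $1/(7776\,d^3)$, where $d$ is the degree. The constant is absolute, and the exponent $3$ is optimal. In characteristic $0$ we also extend the Zhang--Cinkir bound by graph invariants to all such quotients. For the Jacobian itself, we find the best constant in Zhang's Conjecture whenever the toric rank is at most half the genus.
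\end{abstract}

\maketitle

\section{Introduction}

Zhang \cite{Zh4} and Cinkir \cite{C1} bounded the heights of points on a curve in its Jacobian by invariants of the dual graphs of its singular fibers. Their bound says nothing about the image of the curve in a proper quotient of the Jacobian, because a point of large height can have an image of small height. In this paper, we attach graph invariants to each quotient and obtain the following results.

$(i)$ The Effective Bogomolov Conjecture holds in every quotient of dimension at least $2$ and in every characteristic. The lower bound depends only on the degree of the curve, and the exponent of the degree is optimal.

$(ii)$ In characteristic $0$, the bound of Zhang and Cinkir extends to these quotients with no loss in the constant.

$(iii)$ In each genus $g$, we determine the optimal form of Cinkir's graph inequality for fibers of toric rank at most $g/2$.

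The tools are the Hodge index theorem on the square of the curve and explicit functions on the square of each dual graph. We use the electrical language for metrized graphs as in \cite{BR} and \cite{C1}.

\section{The Bogomolov Conjecture for quotients of the Jacobian and main results}\label{sec main}

Let $k$ be an algebraically closed field, $Y$ a smooth projective curve over $k$, and $K=k(Y)$. Let $f:X\to Y$ be a semistable fibration whose generic fiber $C$ is smooth of genus $g\ge2$. Let $J$ be the Jacobian of $C$, and let $\langle\ ,\ \rangle$ be the N\'eron--Tate pairing on $J(\KB)$, scaled so that $\frac12\langle z,z\rangle$ is the height of a symmetric theta divisor. Heights and intersection numbers over a finite extension $K'$ are divided by $[K':K]$.

Let $\cS\cong \mathrm{NS}(J)_\RR$ be the space of Rosati symmetric elements of $\End(J)_\RR$, and let $\tr$ be half the trace on the Tate module. An element $\alpha\in\cS$ has $g$ real eigenvalues, whose sum is $\tr\alpha$. The \textit{rank} of an idempotent is its trace. For $\alpha\ge0$ we set
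$$\ess(\alpha)=\inf_{D\in \mathrm{Div}^1(C_{\KB})}\ \liminf_{x\in C(\KB)}\ \tfrac12\langle\alpha(x-D),x-D\rangle ,$$
where the lower limit is taken along cofinite sets.

For $y\in Y$, let $\ga_y$ be the polarized metrized graph (pm-graph) of the fiber over $y$. For a pm-graph $\ga$, let $\varphi(\ga)$ be Zhang's invariant, and let $\delta_i(\ga)$ be the total length of the edges of type $i$. Type $0$ means nonseparating, and an edge of type $i\geq 1$ separates genus $i$ from genus $g-i$, where $i\le g/2$.

\begin{theorem}[{\cite{Zh1}, \cite{Zh4}, \cite[\S2]{C1}}]\label{thm ZC}
If $\mathrm{char}(k)=0$, then $\ess(1)\ge\frac1{8g+4}\sum_y\varphi(\ga_y)$. Every pm-graph of genus $g$ satisfies
\begin{equation}\label{eqn ZC}
\varphi(\ga)\ge c\,\delta_0(\ga)+\sum_{i\ge1}\frac{2i(g-i)}g\,\delta_i(\ga)
\end{equation}
with $c=\frac{(g-1)^2}{2g(7g+5)}$.
\end{theorem}

Faber \cite{Fa} had treated $g\le4$. The best values of $c$ for $g=2$ and $g=3$ are $\frac1{27}$ and $\frac{17}{288}$ \cite{C2}. Following Wilms \cite{W1}, Looper, Silverman and Wilms \cite{LSW} obtained half of the bound for $\ess(1)$ in every characteristic.

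Now let $\psi:J\to A$ be a surjective homomorphism of abelian varieties over $K$ with $\dim A\ge2$, and let $\cL$ be a symmetric ample line bundle on $A$. Put $\psi_D(x)=\psi(x-D)$ and $d=\deg\psi_D^*\cL$. Let $\pi\in\cS$ be the endomorphism given by $\psi^*\cL$. Then $d=\tr\pi$, and
$$\ess(A,\cL):=\inf_D\ \liminf_x\ \hat h_{\cL}(\psi_D(x))=\ess(\pi).$$
We say that the image of $C$ is \textit{constant} if, for some $D$, the curve $\psi_D(C)$ comes from a curve over $k$ in the $\KB/k$-trace of $A$. In that case $\ess(A,\cL)=0$.

Yamaki \cite{Ya} proved that if some $\psi_D(C)$ has a dense set of points of height at most $\varepsilon$ for every $\varepsilon>0$, then the image of $C$ is constant. Gubler \cite{G1} had treated totally degenerate abelian varieties, and \cite{CGHX} and \cite{XY} treat subvarieties of all dimensions. Uniform height gaps, with constants depending on the dimension and the degree, are proved in \cite{Hu} and \cite{LLY}. Over number fields, bounds polynomial in the degree, with constants depending on $A$, are studied in \cite{DP} and \cite{Ga}. Our main result is the following.

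\begin{theorem}\label{thm main}
Let $k$ have any characteristic. If the image of $C$ in $A$ is not constant, then
$$\ess(A,\cL)>\frac1{7776\,d^3}.$$
More precisely, if $A$ has bad reduction at exactly $s$ points of $Y$, then
$$\ess(A,\cL)\ge\begin{cases}\dfrac1{16\,d^3},&\text{if } s=0,\\[3mm] \dfrac{s}{1728\,(g-1)\,d},&\text{if } s\ge1.\end{cases}$$
\end{theorem}
\begin{proof}
Combine Propositions \ref{prop bad} and \ref{prop good}.
\end{proof}

The first bound does not involve $Y$, $g$, $\dim A$ or the height of $A$. Yamaki's theorem is used only when $s=0$.

\begin{theorem}\label{thm sharp}
Let $\mathrm{char}(k)=0$. There are $f$, $A$ and $\cL$ with $d$ arbitrarily large and $0<\ess(A,\cL)\le288/d^3$.
\end{theorem}
\begin{proof}
The examples are constructed in \S\ref{sec examples}.
\end{proof}

In \S\ref{sec graphs} we attach an invariant $\varphi_\alpha(\ga_y)$ to each nonzero idempotent $\alpha\in\cS$, and we bound it from below by a weighted count of nodes. We have $\varphi_1=\varphi$, so the next theorem contains the height bound of Theorem \ref{thm ZC}.

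\begin{theor.em}\label{thm twisted}
\end{theor.em}
\begin{theorem}\label{thm quotient}
Let $\mathrm{char}(k)=0$, and let $\alpha\in\cS$ be the rational idempotent of a quotient of $J$ of dimension $m\ge2$. Then
$$\ess(\alpha)\ge\frac1{8m+4}\sum_y\varphi_\alpha(\ga_y).$$
\end{theorem}
\begin{proof}
Apply (\ref{eqn minima}) and Proposition \ref{prop char0}.
\end{proof}

The first Betti number of $\ga_y$ is the toric rank of $J$ at $y$. When it is at most $g/2$, we can make (\ref{eqn ZC}) optimal.

\begin{theorem}\label{thm toric}
Let $1\le b\le g/2$. The largest $c$ for which (\ref{eqn ZC}) holds on all pm-graphs of genus $g$ and first Betti number $b$ is
$$c(g,b)=\frac{g-1}{6g}-\frac{(b-1)\max\{3b+1-g,\,0\}}{6g\,(b+1)^2}.$$
\end{theorem}
\begin{proof}
See \S\ref{sec toric}.
\end{proof}

\begin{remark}
Two stronger statements are not proved here. First, when $\psi_D$ is birational onto its image, one would like a bound proportional to $\delta/d^3$, where $\delta$ is the total number of nodes of $f$. Our local estimate does not detect all nodes, and for $A=J$ Theorem \ref{thm main} is weaker than Theorem \ref{thm quotient} in its dependence on them. Second, we do not determine the best constant for $b>g/2$. The formula in Theorem \ref{thm toric} fails for $b=g=3$, where it would give $\frac1{16}>\frac{17}{288}$.
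\end{remark}

\section{Metrized graphs and the invariants of an idempotent}\label{sec graphs}

Let $(\ga,\mathbf q)$ be a pm-graph of genus $g$, with total length $\ell$, resistance function $r$ and tau constant $\tau$. Let $K_\ga=\sum_v(\mathrm{val}(v)-2+2\mathbf q(v))v$, and put $\theta=r(K_\ga,K_\ga)$. Let $\mu$ be the admissible measure and $G$ its Green's function, and put $a=\frac12\iint r\,d\mu\, d\mu=\int G(x,x)\,d\mu$. By \cite[\S4]{C1},
\begin{equation}\label{eqn cinkir}
a=\frac{(2g-1)\tau}{g^2}+\frac\theta{8g^2},\qquad
\varphi=\frac{(5g-2)\tau}g+\frac\theta{4g}-\frac\ell4=2ga+\tau-\frac\ell4 .
\end{equation}

Orient the edges, and let $\ell_e$ be the length of an edge $e$. Let $\cH\subset L^2(\ga,dx)$ be the space of harmonic forms, that is, functions which are constant on edges and satisfy Kirchhoff's law. For $x$ not a vertex, let $\omega_x\in\cH$ represent evaluation at $x$, and put $B(x,z)=\omega_x(z)$. Then $g\mu=\sum_v\mathbf q(v)\delta_v+B(x,x)\,dx$.

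\begin{lemma}\label{lem h}
For $x$ not a vertex, put $h_x(z)=\frac12\partial_xr(x,z)$. The function $h_x$ is harmonic off $x$, takes values in $[-\frac12,\frac12]$, has one-sided limits $\pm\frac12$ at $x$, and has derivative $\omega_x$. Moreover,
$$\int h_x(z)^2dx=\tau,\qquad\int(h_x(z)-h_x(w))^2dx=r(z,w),\qquad \iint rB^2\,dx\,dz=\frac\ell4-\tau .$$
\end{lemma}
\begin{proof}
By \cite[\S14]{BR}, we have $\Delta_zr(x,z)=2\mu_{\rm can}-2\delta_x$, and the first integral is $\tau$. Differentiating in $x$ shows that $h_x$ is harmonic off $x$. The limits follow from $r(x,z)=|x-z|-B(x,x)|x-z|^2$ for $z$ near $x$, and the range follows from the maximum principle. Thus $h_x'\in\cH$, and integration by parts gives $\int h_x'\,\omega=\omega(x)$ for $\omega\in\cH$. The second integral is the energy of the unit current from $z$ to $w$.

The function $u=\frac14-h_x^2$ is continuous and vanishes at $x$, and $\Delta u=2B(x,z)^2dz$ off $x$. Hence
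$$2\int r(x,z)B(x,z)^2dz=\int u\,\Delta_z r=2\int u\,d\mu_{\rm can}.$$
Integrating over $x$ gives the third identity.
\end{proof}

Now let $\ga=\ga_y$, with the components of the stable model as vertices. There are at most $3g-3$ edges, each of length at least $1$. Let $J_v$ be the Jacobian of the normalized component $C_v$. The algebra
$$\mathcal R=\End\Big(\prod_vJ_v\Big)_\RR\times\End(\cH)$$
carries an involution and a positive trace $\tr$ with $\tr 1=g$. Endomorphisms of $J$ act on the abelian and toric parts of its reduction. This gives a homomorphism $\End(J)_\RR\to\mathcal R$ respecting the involution and the trace. Define an $\mathcal R$-valued measure of total mass $1$ on $\ga$ by
$$\sigma=\sum_v\mathrm{pr}_v\,\delta_v+(\omega_x\otimes\omega_x)\,dx ,$$
where $\mathrm{pr}_v$ is the projection onto $J_v$.

For an idempotent $\alpha\in\cS$ of rank $m\ge 1$, put $\sigma_\alpha=\alpha\sigma\alpha$ and $\nu_\alpha=\tr\sigma_\alpha$. Define a signed measure $\Lambda$ on $\ga\times\ga$ by
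$$\Lambda(u\otimes w)=2\tr\big(\sigma_\alpha(u)\sigma_\alpha(w)\big)-\tfrac2m\,\nu_\alpha(u)\nu_\alpha(w).$$
Both marginals of $\Lambda$ vanish, and $\Lambda(u\otimes u)\ge0$ by the Cauchy--Schwarz inequality. We set
$$\varphi_\alpha(\ga)=\Lambda(G)=-\tfrac12\Lambda(r).$$

Let $p_e$ be the $\nu_\alpha$-mass of the open edge $e$. If $p_e>0$, its $\sigma_\alpha$-mass is $p_e\Pi_e$, where $\Pi_e$ is the orthogonal projection onto a line in $\alpha\cH$. We have $\sum_ep_e=\dim\alpha\cH$. Let $\beta_e$ be the function equal to $t(1-t)$ on $e$, where $t\in[0,1]$ is an affine parameter, and to $0$ elsewhere. For $p_e,p_{e'}>0$,
\begin{equation}\label{eqn bumps}
\Lambda(\beta_e\otimes\beta_{e'})=\frac{p_ep_{e'}\kappa_{ee'}}{18},\qquad
\kappa_{ee'}=\tr\Big(\big(\Pi_e-\tfrac\alpha m\big)\big(\Pi_{e'}-\tfrac\alpha m\big)\Big),\qquad\kappa_{ee}=1-\frac1m .
\end{equation}

\begin{proposition}\label{prop phi}
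We have $\varphi_1=\varphi$. For a bridge $e$, let $T_e$ be the $\sigma_\alpha$-mass of one side of $e$. Then
$$\varphi_\alpha(\ga)\ge\frac{m-1}{6m}\sum_e p_e^2\,\ell_e+2\sum_{e\ \mathrm{bridge}}\Big(\tr T_e^2-\frac{(\tr T_e)^2}m\Big)\ell_e .$$
\end{proposition}
\begin{proof}
By definition, $\varphi_1=2ga-\iint rB^2$. This is $\varphi$ by Lemma \ref{lem h} and (\ref{eqn cinkir}).

Let $(u_j)$ be an orthonormal basis of the functions of finite energy modulo constants. Then $r(x,z)=\sum_j(u_j(x)-u_j(z))^2$, so $\varphi_\alpha=\sum_j\Lambda(u_j\otimes u_j)$. Include in the basis the functions $\sqrt{3\ell_e}\,\beta_e$. For each bridge $e$, include also the function which is affine on $e$ and equals $\sqrt{\ell_e}$ and $0$ on the two sides. Dropping the other terms gives the inequality.
\end{proof}

For a function $\phi(x,z)$ on $\ga\times\ga$, put
$$\cE(\phi)=\iint(\partial_x\phi)^2\,dx\,d\nu_\alpha(z)+\iint(\partial_z\phi)^2\,d\nu_\alpha(x)\,dz .$$
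The next estimate is the local input for Theorem \ref{thm main}. On Riemann surfaces, Wilms \cite{W2} uses projections analogous to the $\Pi_e$ as test functions for $\varphi$.

\begin{proposition}\label{prop local}
Suppose that $b=\dim\alpha\cH\ge1$, and put $S=\sum_{p_e>0}1/\ell_e$. Some linear combination $\phi$ of the functions $\beta_e\otimes\beta_{e'}$ satisfies
$$2\Lambda(\phi)-\cE(\phi)\ge\frac5{36}\Big(1-\frac1m\Big)^2\,\frac bS .$$
\end{proposition}
\begin{proof}
We use only edges with $p_e>0$, and put $z_e=1/(p_e\ell_e)$. The functions $\beta_e\otimes\beta_{e'}$ are orthogonal for $\cE$, and
$$\cE(\beta_e\otimes\beta_{e'})=\tfrac1{90}\,p_ep_{e'}(z_e+z_{e'}).$$
Optimizing each coefficient with (\ref{eqn bumps}), we find $\phi$ such that
$$2\Lambda(\phi)-\cE(\phi)=\frac5{18}\sum_{e,e'}\frac{p_ep_{e'}\kappa_{ee'}^2}{z_e+z_{e'}} .$$

For weights $w_e\ge0$, the matrix $(\sqrt{w_ew_{e'}}\,\kappa_{ee'})$ is a Gram matrix with trace $(1-\frac1m)\sum w_e$. Its rank is at most $b^2$, because each $\Pi_e-\alpha/m$ lies in the image of $\End(\alpha\cH)$ under the linear map $T\mapsto T-(\tr T)\alpha/m$. Therefore
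$$\sum_{e,e'}w_ew_{e'}\kappa_{ee'}^2\ge\frac1{b^2}\Big(1-\frac1m\Big)^2\Big(\sum_ew_e\Big)^2 .$$
Take $w_e=p_e\exp(-tz_e)$ and integrate over $t>0$. This gives
$$\sum_{e,e'}\frac{p_ep_{e'}\kappa_{ee'}^2}{z_e+z_{e'}}\ge\frac1{b^2}\Big(1-\frac1m\Big)^2\sum_{e,e'}\frac{p_ep_{e'}}{z_e+z_{e'}} .$$
Finally, $\sum p_ep_{e'}=b^2$ and $\sum p_ep_{e'}(z_e+z_{e'})=2bS$. By Cauchy--Schwarz, the last sum is at least $b^3/(2S)$.
\end{proof}

\section{Intersection numbers on the square of the curve}\label{sec square}

We use adelic line bundles (\cite{Zh2}, \cite{YZ}), written additively, and denote the class of a fiber by $F$. Intersection numbers of nef adelic line bundles are nonnegative. We need two further facts.

If $\bar L$ is a nef adelic line bundle of positive degree on $C$, the inequalities of successive minima (\cite{Zh2}, \cite[\S4]{G1}) give
\begin{equation}\label{eqn minima}
\frac{\bar L^2}{2\deg L}\le\liminf_x h_{\bar L}(x)\le\frac{\bar L^2}{\deg L}.
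\end{equation}

On a smooth projective variety of dimension $n$ over $K$, let $\bar M$ be integrable, and let $\bar Q$ be nef with $Q$ big. The Hodge index theorem \cite[Theorem 3.1]{Ca} states that
\begin{equation}\label{eqn hodge}
M\cdot Q^{n-1}=0\quad\Longrightarrow\quad\bar M^2\cdot\bar Q^{n-1}\le0 .
\end{equation}
It holds for the real classes below by approximation.

For $\alpha\in\cS$, let $\bar\cL_\alpha$ be the corresponding symmetric class on $J$ with its canonical metric. It is linear in $\alpha$, and nef if $\alpha\ge0$. On $J\times J$, put $\bar\cP_\alpha=(p_1+p_2)^*\bar\cL_\alpha-p_1^*\bar\cL_\alpha-p_2^*\bar\cL_\alpha$. Given $D$, let $j(x)=x-D$, and set
$$\bar L_\alpha=\bar L_{\alpha,D}=j^*\bar\cL_\alpha,\qquad\bar P_\alpha=(j\times j)^*\bar\cP_\alpha .$$
Then $\deg L_\alpha=\tr\alpha$, and $P_\alpha$ has degree $0$ on the fibers of both projections. We write $p_{1*}$ for the Deligne pairing along the first projection \cite[\S4]{YZ}.

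\begin{lemma}\label{lem deligne}
$(i)$ We have $p_{1*}(\bar P_\alpha^2)=-2\bar L_{\alpha^2}$.

$(ii)$ Let $\alpha\ge0$ be rational, with at least two nonzero eigenvalues counted with multiplicity, and let $n=\tr\alpha$. There is a divisor $D_0$ of degree $1$ with $L_{\alpha,D_0}\sim_\QQ nD_0$. For $D=D_0$ we have $p_{1*}(\bar P_\alpha\cdot p_2^*\bar L_\alpha)=0$. Moreover, $\bar L_{\alpha,D}^2\ge\bar L_{\alpha,D_0}^2$ for every $D$.
\end{lemma}
\begin{proof}
Let $\bar\cP$ be the pullback of $\bar\cP_\alpha$ to $J\times C$. The adelic line bundles $p_{1*}(\bar\cP^2)$ and $p_{1*}(\bar\cP\cdot p_2^*\bar L_\alpha)$ on $J$ are eigenvectors of $[2]^*$, with eigenvalues $4$ and $2$. Their metrics are therefore canonical, and they are determined by their underlying classes. For $\alpha=1$ the first class is $-2\cL_1$, by the classical formula for the Poincar\'e bundle. Since $\cP_\alpha=(\alpha\times1)^*\cP_1$ for integral $\alpha$, in general it is $-2\cL_{\alpha^2}$. This proves $(i)$.

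Replacing $D$ by $D+z$ changes $L_{\alpha,D}-nD$ by $(\alpha-n)z$. As $\alpha-n$ is invertible and $J(\KB)$ is divisible, $D_0$ exists. For $D=D_0$, the second class is $n$ times the pairing of $\cP$ with the divisor $D_0$. This is trivial, because $\cP_\alpha$ is trivial on $J\times\{0\}$.

Finally, let $\bar\cP_z$ be the restriction of $\bar\cP$ to $\{z\}\times C$. We have shown that $\bar\cP_z^2=-\langle\alpha^2z,z\rangle$ and $\bar\cP_z\cdot\bar L_{\alpha,D_0}=0$. Numerically, $\bar L_{\alpha,D_0-z}=\bar L_{\alpha,D_0}+\bar\cP_z+\frac12\langle\alpha z,z\rangle F$. Hence
$$\bar L_{\alpha,D_0-z}^2=\bar L_{\alpha,D_0}^2+\langle(n\alpha-\alpha^2)z,z\rangle\ge\bar L_{\alpha,D_0}^2 .$$
\end{proof}

In the rest of this section, $\alpha\in\cS$ is an idempotent of rank $m\ge2$. We write
$$\bar L=\bar L_\alpha,\qquad\bar P=\bar P_\alpha,\qquad\bar N=p_1^*\bar L+p_2^*\bar L,\qquad H=\bar L^2 .$$
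Lemma \ref{lem deligne}$(i)$ and the projection formula give
\begin{equation}\label{eqn numbers}
N^2=2m^2,\quad N\cdot P=0,\quad P^2=-2m,\qquad\bar N^3=6mH,\quad\bar N\cdot\bar P^2=-4H .
\end{equation}

\begin{lemma}\label{lem measures}
At each $y\in Y$, the measures $c_1(\bar L)$, $c_1(\bar N)^2$ and $c_1(\bar P)^2$ are supported on the skeleta $\ga_y$ and $\ga_y\times\ga_y$, and
$$c_1(\bar L)=\nu_\alpha,\qquad c_1(\bar N)^2=2\,\nu_\alpha\otimes\nu_\alpha,\qquad c_1(\bar P)^2+\tfrac1m\,c_1(\bar N)^2=-\Lambda .$$
\end{lemma}
\begin{proof}
We use Gubler's formula \cite[\S6]{G2}. Consider an $n$-dimensional subvariety of an abelian variety, with a strictly semistable model, and a canonically metrized ample line bundle. Its measure is supported on the skeleton. On the open simplex of a stratum $Z$ of dimension $i$, it is $\frac{n!}{i!}\deg(Z)\det(Q_Z)$ times Lebesgue measure. Here $\deg(Z)$ is the degree of the closure of $Z$ for the induced bundle on the abelian part of the reduction, and $Q_Z$ is the pullback of the monodromy form, in integral coordinates.

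Apply this to $C\subset J$ and $C^2\subset J^2$, after a finite extension of $K$. For $C^2$, use a small resolution of the product model, which divides each square into two triangles. By multilinearity, the formula holds for all classes. The monodromy form of $\cL_\alpha$ is the form on $\cH$ defined by $\alpha$, and the tropical Abel--Jacobi map has derivative $\omega_x$ \cite{BRa}.

Thus $c_1(\bar L)$ has mass $\tr(\alpha\,\mathrm{pr}_v)$ at $v$, and density $\|\alpha\omega_x\|^2$ on the edges. This is the first equality, and the second follows from it. The measure $c_1(\bar P)^2$ has density $-2\big((\alpha\omega_x)(z)\big)^2$ on the triangles. Its mass at $(v,w)$ is the self-intersection $-2\tr(\alpha\,\mathrm{pr}_v\,\alpha\,\mathrm{pr}_w)$ of the induced correspondence on $C_v\times C_w$. The one-dimensional strata are fibers or exceptional curves, on which this correspondence has degree $0$. These are the terms of $-2\tr(\sigma_\alpha\otimes\sigma_\alpha)$, which proves the third equality.
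\end{proof}

The Hodge index theorem on $C^2$ is applied to $\alpha=1$ in \cite{W1} and \cite{LSW}, where $\bar P^3$ is known by adjunction. For general $\alpha$ we have no such formula. We eliminate $\bar P^3$ by averaging over the sum and difference maps. The underlying comparison of canonical measures goes back to \cite{Zh3} and \cite{G1}.

\begin{proposition}\label{prop anychar}
Let $k$ have any characteristic, and let $b_y$ be the rank of $\alpha$ on the harmonic forms of $\ga_y$. For every $D$,
$$\bar L_\alpha^2\ge\frac1{432\,(g-1)}\sum_yb_y .$$
\end{proposition}
\begin{proof}
For each $y$ with $b_y\ge1$, choose $\phi_y$ as in Proposition \ref{prop local}. These functions define a metric $\phi$ on the trivial bundle of $C^2$.

This metric is integrable. Indeed, the functions $u=\beta_e(x)\pm\beta_{e'}(z)$ define integrable metrics. So do their squares $u^2=\sup_{|t|\le1}(2tu-t^2)$, since finite maxima and uniform limits preserve semipositivity. Each $\beta_e\otimes\beta_{e'}$ is a combination of two such squares.

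By the projection formula and Lemma \ref{lem measures},
$$\bar N\cdot\phi^2=-\sum_y\cE(\phi_y),\qquad\big(\bar P^2+\tfrac1m\bar N^2\big)\cdot\phi=-\sum_y\Lambda(\phi_y).$$
The classes $\bar N\pm\bar P$ are nef, being the pullbacks of $\bar\cL_\alpha$ by $j(x)\pm j(z)$. Their underlying classes are big, since $(N\pm P)^2=2m(m-1)$. Put $\bar R=\frac1m\bar N-\phi$. By (\ref{eqn numbers}), we have $(N\pm P)\cdot(P\pm R)=0$. So (\ref{eqn hodge}) gives $(\bar N\pm\bar P)\cdot(\bar P\pm\bar R)^2\le0$. The average of these two inequalities is
$$0\ge\bar N\cdot\bar P^2+\bar N\cdot\bar R^2+2\bar P^2\cdot\bar R
=-\Big(4+\frac2m\Big)H+\sum_y\big(2\Lambda(\phi_y)-\cE(\phi_y)\big).$$
Now apply Proposition \ref{prop local}, in which $S\le3g-3$. For $m\ge2$ we have $\frac5{36}(1-\frac1m)^2/(4+\frac2m)\ge\frac1{144}$, and the bound follows.
\end{proof}

\begin{proposition}\label{prop char0}
If $\mathrm{char}(k)=0$ and $\alpha$ is rational, then $(4+\frac2m)\bar L_\alpha^2\ge\sum_y\varphi_\alpha(\ga_y)$ for every $D$.
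\end{proposition}
\begin{proof}
By Lemma \ref{lem deligne}$(ii)$ we may take $D=D_0$. Let $\Delta_D$ be the Gross--Schoen cycle on $C^3$. For correspondences $t_i$ rigidified at $D$, Zhang \cite[\S2.3]{Zh4} proved that the height pairing of $\Delta_D$ with $(t_1\otimes t_2\otimes t_3)\Delta_D$ is the intersection number of the three canonically metrized $t_i$. The metrized correspondence inducing $\alpha$ is $-\bar P_\alpha$. Since $1\otimes\alpha\otimes\alpha$ is a self-adjoint idempotent, the cycle $Z=(1\otimes\alpha\otimes\alpha)\Delta_D$ has height $-\bar P_1\cdot\bar P^2$. The cycle $Z$ is primitive, because $Z\cdot p_i^*D=0$ for each $i$. In characteristic $0$ its height is therefore nonnegative, by the Hodge index theorem for primitive cycles (see \cite[\S\S1.4, 2.4]{Zh4}).

Give the diagonal $\Delta$ and $D$ their admissible metrics. Then $-\bar P_1=\bar\Delta-p_1^*\bar D-p_2^*\bar D+\bar D^2F$, and the Green's function of $\bar\Delta$ restricts to $G$ on the skeleton \cite[\S\S2.5, 3.5]{Zh4}. Also $\bar P|_\Delta=2\bar L$. With Lemma \ref{lem deligne}$(i)$, we get
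$$0\le-\bar P_1\cdot\bar P^2=4H+\sum_y\int G\,c_1(\bar P)^2+4\bar D\cdot\bar L-2m\bar D^2 .$$
The last two terms add up to $\frac2mH-\frac2m(\bar L-m\bar D)^2$. The class $\bar L-m\bar D$ is vertical, with curvature $\nu_\alpha-m\mu$. Its square is thus $-\sum_y\iint G\,d\nu_\alpha\, d\nu_\alpha$. By Lemma \ref{lem measures}, the right hand side equals $(4+\frac2m)H-\sum_y\Lambda(G)$.
\end{proof}

\section{Lower bounds for an arbitrary polarization}\label{sec polarization}

We return to $A$, $\cL$ and $\pi$. The nonzero eigenvalues $\lambda_1\ge\lambda_2\ge\cdots$ of $\pi$ are positive. They are the roots of a monic polynomial $\chi\in\mathbb Z[t]$ of degree $\dim A$.

\begin{proposition}\label{prop bad}
If $A$ has bad reduction at $s\ge1$ points, then
$$\ess(A,\cL)\ge\frac s{1728\,(g-1)\,d}\qquad\text{and}\qquad\ess(A,\cL)>\frac s{7776\,d^3}.$$
\end{proposition}
\begin{proof}
Let $\alpha\in\RR[\pi]$ be the spectral idempotent for the eigenvalues that are at least $1$. The image of $\pi$ is isogenous to $A$. So at a point $y$ of bad reduction of $A$, the action of $\pi$ on the character lattice of the toric part is nonzero. The product of its nonzero eigenvalues there is a positive integer, so one of them is at least $1$. Hence $b_y\ge1$ for $\alpha$.

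If $\alpha$ has rank at least $2$, then $\pi\ge\alpha$ and Proposition \ref{prop anychar} give
$$\bar L_\pi^2\ge\bar L_\alpha^2\ge\frac s{432(g-1)} .$$

Suppose that $\alpha$ has rank $1$. Every irreducible factor of $\chi$ has a root that is at least $1$, so $\chi$ is irreducible. The spectral idempotent $\alpha'$ of $\lambda_2$ therefore has rank $1$, and $\lambda_1\lambda_2\ge\prod_i\lambda_i\ge1$. By (\ref{eqn hodge}) on $C$, we have $(\bar L_\alpha-\bar L_{\alpha'})^2\le0$. Applying Proposition \ref{prop anychar} to $\alpha+\alpha'$, we obtain
$$\bar L_\pi^2\ge2\lambda_1\lambda_2\,\bar L_\alpha\cdot\bar L_{\alpha'}\ge\tfrac12\,\bar L_{\alpha+\alpha'}^2\ge\frac s{864(g-1)} .$$
In both cases, (\ref{eqn minima}) gives the first inequality.

For the second, let $C'$ be the normalization of the image of $C$ in the $A$-torsor $\mathrm{Pic}^1(C)/\ker\psi$. The map $C\to C'$ is finite and flat, so $C'$ is smooth. The map $\psi$ factors through the Jacobian of $C'$, which is isogenous to a factor of $J$. Hence $C'$ has genus $g'\ge2$ and semistable reduction. Replacing $C$ by $C'$ leaves $\ess(A,\cL)$ unchanged and does not increase $d$. Since $3\cL$ is very ample, $C'_{\KB}$ is birational to a projective curve of degree at most $3d$. Thus $g'\le\frac12(3d-1)(3d-2)$, and $g'-1<\frac92d^2$. Now apply the first inequality to $C'$.
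\end{proof}

For smooth fibrations, Cinkir used Par\v sin's lower bound for the integer $\omega_{X/Y}^2$. In its place we use an intersection number on $C^3$, taken along the difference map of \cite{Zh3}.

\begin{proposition}\label{prop good}
If $A$ has good reduction everywhere and the image of $C$ is not constant, then $\ess(A,\cL)\ge1/(16\,d^3)$.
\end{proposition}
\begin{proof}
Take $D=D_0$ as in Lemma \ref{lem deligne}$(ii)$ for $\pi$, and put $H=\bar L_\pi^2$. By Yamaki's theorem and (\ref{eqn minima}), we have $H>0$.

Let $\bar M$ be the pullback of $\bar\cL$ by the $K$-morphism $(x,z)\mapsto\psi(x-z)$. On $C^3$, consider
$$I=(p_{12}^*\bar M)^2\cdot(p_{13}^*\bar M)^2 .$$
The canonical metric of $\cL$ comes from a line bundle on the abelian scheme over $Y$. So $I$ is an intersection number of line bundles on a projective model of $C^3$ over $Y$, and $I\in\mathbb Z$.

We have $\bar M=p_1^*\bar L_\pi+p_2^*\bar L_\pi-\bar P_\pi$. Lemma \ref{lem deligne} gives $p_{1*}(\bar M^2)=2\bar L_\rho+HF$ numerically, where $\rho=d\pi-\pi^2$. Therefore
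$$I=(2\bar L_\rho+HF)^2=4\bar L_\rho^2+4H\tr\rho .$$
Here $0\le\rho\le d\pi$, and $0<\tr\rho\le d^2$ because $\dim A\ge2$. It follows that $0<I\le8d^2H$, and so $H\ge1/(8d^2)$. By Lemma \ref{lem deligne}$(ii)$ the same bound holds for every $D$, and (\ref{eqn minima}) completes the proof.
\end{proof}

\section{Examples with small essential minimum}\label{sec examples}

We prove Theorem \ref{thm sharp} with a classical construction: ample surfaces in an abelian threefold, fibered over an elliptic curve.

Let $E$ be an elliptic curve over $k$, let $n\ge1$, and put $\eta=n^4+n^2+1$. A rational quadratic form in the coordinates of $E^3$ defines a divisor class, where the square of an integral linear form corresponds to the pullback of the origin. Write the coordinates as $(w,z)=(w_1,w_2,z)$, and consider
$$\Theta=(nw_1+z)^2+(w_1+nw_2)^2+w_2^2=q(w-\xi z)+\frac{z^2}\eta .$$
Here $\xi\in\QQ^2$ is obtained by completing the square, and the binary form $q$ has trace $2(n^2+1)$ and determinant $\eta$. The class $\Theta$ is a principal polarization.

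Let $X\in|3\Theta|$ be general, so that $X$ is a smooth surface, and let $f:X\to Y=E$ be the projection to $z$. As $3\Theta$ is very ample, the pairs $(x,X)$ for which $X$ meets the fiber of $z$ singularly at $x$ form a smooth variety of dimension $\dim|3\Theta|$. By generic smoothness, the critical scheme of $f$ is finite and reduced. So the fibers of $f$ are nodal. They are connected because they are ample, and they contain no rational curves. Thus $f$ is semistable. It is not isotrivial, since $\omega_{X/Y}^2=(3\Theta)^3=162$.

The generic fiber $C$ is an ample curve in $A=E_K^2$, and it is not constant. Let $\cL$ be the product polarization $|w|^2$. Then $d=3\tr q=6(n^2+1)$. Translation by a point of $A(\KB)$ representing $-\xi z$ turns the inclusion of $C$ into a map $\psi_D$. For this $D$, the class $\bar L_\pi$ is the restriction of $|w-\xi z|^2$ to $X$. Hence
$$\bar L_\pi^2=\big(|w-\xi z|^2\big)^2\cdot3\Theta=\frac6\eta .$$
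By (\ref{eqn minima}) and the inequality $(n^2+1)^2\le\frac43\eta$,
$$\ess(A,\cL)\le\frac1{(n^2+1)\,\eta}\le\frac{288}{d^3}.$$
Positivity follows from Proposition \ref{prop good}.

\section{Polarized metrized graphs with small first Betti number}\label{sec toric}

The proof of Theorem \ref{thm toric} rests on a sharp lower bound for the invariant $a$.

\begin{lemma}\label{lem a}
Let $\ga$ be a bridgeless pm-graph of genus $b\ge2$ with $\mathbf q\equiv0$. Then $a\ge\frac{\ell}{6(b+1)}$.
\end{lemma}
\begin{proof}
Fix a point $x$ that is not a vertex. Let $W$ be the distribution function of $h_x$ under $\mu$, and let $\bar h_x$ be its mean. Put
$$\gamma_x=\int_{-1/2}^{1/2} W(1-W)\,dt=\frac12\iint|h_x(z)-h_x(w)|\,d\mu(z)\,d\mu(w).$$
By Lemma \ref{lem h}, we have $\iint h_x^2\,d\mu\,dx=\tau$ and $\int\bar h_x^2\,dx=\tau-a$. The current through each level set of $h_x$ is $B(x,x)$. So $h_x$ sends the measure $B(x,z)^2dz$ to $B(x,x)\,dt$ on $[-\frac12,\frac12]$.

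Choose $\Phi$ with $\Phi'=W-\frac12+\bar h_x$. Then $\int\Phi'=0$, so $u=\Phi\circ h_x$ is continuous on $\ga$. We have
$$u(x)-\int u\,d\mu=\int\Phi'^2=\frac14-\bar h_x^2-\gamma_x,\qquad\int u'^2=B(x,x)\int\Phi'^2 .$$
Since $(u(x)-\int u\,d\mu)^2\le G(x,x)\int u'^2$, it follows that $G(x,x)B(x,x)\ge\frac14-\bar h_x^2-\gamma_x$. Integration over $x$ gives
\begin{equation}\label{eqn gini}
\frac\ell4-\tau-(b-1)a\le\int\gamma_x\,dx .
\end{equation}

As $B(x,z)^2\le B(x,x)B(z,z)$, the image of $b\mu$ under $h_x$ is $dt+(b-1)\rho_x$, where $\rho_x$ is a probability measure. Let $s_x$ be the standard deviation of $\rho_x$. The two moment identities above become
$$(b-1)\iint t^2d\rho_x\,dx=b\tau-\frac\ell{12},\qquad(b-1)^2\int s_x^2\,dx=b^2a-b\tau-\frac{(b-1)\ell}{12}.$$
Glasser's inequality \cite{Gl} states that $\frac12\iint|t-t'|\,d\rho_x\,d\rho_x\le s_x/\sqrt3$. (It is Cauchy--Schwarz for the quantile function.) Also $s_x/\sqrt3\le(b+1)s_x^2+\frac1{12(b+1)}$. Expanding $\gamma_x$, we get
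$$b^2\gamma_x\le\frac16+(b-1)\Big(\frac14+\int t^2d\rho_x\Big)+(b-1)^2\Big((b+1)s_x^2+\frac1{12(b+1)}\Big).$$
Integrate this and insert it in (\ref{eqn gini}). The terms in $\tau$ cancel, and what remains is $2b^3a\ge b^3\ell/(3(b+1))$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm toric}]
By additivity \cite[\S\S4.3, 4.4]{Zh4}, contracting a bridge $e$ of type $i$ lowers $\varphi$ by exactly $2i(g-i)\ell_e/g$. So we may assume that $\ga$ is bridgeless. Put $T=\frac\ell2-6\tau$ and $\Psi=(g-1)\ell-6g\varphi$. By (\ref{eqn cinkir}),
$$\Psi=(5g-2)T-\tfrac32\theta .$$
If $b=1$, then $\ga$ is a circle, $T=0$ and $\Psi\le0$. Assume now that $b\ge2$.

Let $K_0=\sum_v(\mathrm{val}(v)-2)v$ and $\theta_0=r(K_0,K_0)$. For bridgeless graphs, Cinkir \cite[\S\S3, 4]{C1} gives $\tau\le\ell/12$ and $\tau\ge\frac\ell{12}-\frac16r(v,K_0)$ for every vertex $v$. That is, $0\le T\le r(v,K_0)$. Consequently,
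$$\theta\ge\theta_0+4(g-b)T,\qquad\theta_0\ge(2b-2)T .$$
Lemma \ref{lem a} and (\ref{eqn cinkir}), applied to $(\ga,0)$, give also $\frac32\theta_0\ge(4b-2)T-\frac{b-1}{b+1}\ell$. We obtain
$$\Psi\le(3b+1-g)\,T\qquad\text{and}\qquad\Psi\le\frac{b-1}{b+1}\,\ell-(g-2b)\,T .$$
If $g\ge3b+1$, the first inequality shows that $\Psi\le0$. Otherwise, add the two inequalities with the nonnegative weights $g-2b$ and $3b+1-g$. This yields
$$\Psi\le\frac{(b-1)(3b+1-g)}{(b+1)^2}\,\ell .$$
In every case, $\varphi\ge c(g,b)\ell$.

A bouquet of $b$ circles, with $\mathbf q=g-b$ at its vertex, has $\Psi=0$. Next take two vertices joined by $b+1$ edges of equal length, with $\mathbf q=g-b$ at one of them. The resistance between the vertices is $r=\ell/(b+1)^2$. We have $T=(b-1)r$ and $\theta=2(b-1)(2g-b-1)r$, so $\Psi=(b-1)(3b+1-g)r$. Hence $c(g,b)$ is attained.
\end{proof}

\end{document}
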